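# Unique ergodicity of the $O(N)$ $\varphi^4_2$ dynamics at all temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $O(N)$-symmetric $\varphi^4_2$ SPDE on the plane has exactly one invariant measure for every $N\ge2$, every coupling constant and every mass. The law of the solution converges to this measure uniformly in the initial condition. No bound on the susceptibility and no log-Sobolev inequality is assumed. The proof has three parts. A linear propagation speed estimate shows that all long-time limits are stationary. A local entropy inequality shows that stationary measures are Gibbs measures. Finally, a Mermin–Wagner argument and a Lee–Yang theorem with complex transverse fields show that the Gibbs measure is unique. In particular, the two-dimensional linear sigma model has a unique, Euclidean invariant, clustering infinite volume limit at all couplings.

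## 1 Introduction and main results

Let $N\ge 2$, $\lambda>0$ and $\mu\in\mathbb R$. We study the equation
$$
\partial_t\varphi=-A\varphi-V'(\varphi)+\sqrt2\,\dot W,\qquad A=1-\Delta,\qquad V'(\varphi)=\lambda\,{:}|\varphi|^2\varphi{:}+\mu\varphi, \tag{1.1}
$$
for an $\mathbb R^N$-valued field on $\mathbb R^2$. Here $\dot W$ is space-time white noise, and Wick ordering always refers to the covariance $A^{-1}$ on the plane. The state space is the weighted Besov–Hölder space $E=C^{-\alpha}(\rho)$, with $\alpha,\sigma>0$ small and $\rho(x)=(1+|x|^2)^{-\sigma/2}$. We write $(P_t)$ for the Markov semigroup on $E$, and $\nu_L$ for the $O(N)$ $\varphi^4$ measure on the torus $\mathbb T_L=[-L,L)^2$.

**Theorem 1.1.** *For all $N\ge2$, $\lambda>0$ and $\mu\in\mathbb R$, the SPDE (1.1) has a unique invariant probability measure $\nu$ on $E$. For every bounded continuous $F:E\to\mathbb R$,*
$$
\lim_{t\to\infty}\ \sup_{\varphi_0\in E}\big|P_tF(\varphi_0)-\mathbb E_\nu[F]\big|=0 .
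$$

**Theorem 1.2.** *The measure $\nu$ is the only regular Gibbs measure (Definitions 2.2 and 2.5), and $\nu_L\to\nu$ as $L\to\infty$. It is invariant under $O(N)$ and under all Euclidean motions, it is reflection positive, and its tail $\sigma$-algebra is trivial. In particular, it is clustering.*

For $N=1$, Bauerschmidt, Dagallier and Weber [BDW] proved uniqueness and exponential convergence whenever the susceptibility is finite, and Peroni and Weber [PW] extended this to three dimensions. Some restriction on $\mu$ is necessary there, since the scalar model has two phases for $\mu\ll0$ [GJS]. Both papers rely on the log-Sobolev inequality of [BD], whose proof uses scalar correlation inequalities. The method of Duch, Hairer, Yi and Zhao [DHYZ] extends to vector fields but needs weak coupling. Whether the measures $\nu_L$ of the $O(N)$ model have a unique limit is asked by Delgadino and Smith [DS], who study the large $N$ limit.

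A uniform log-Sobolev inequality should not be available in the generality of Theorem 1.1. For $N=2$ and $\mu\ll0$ one expects a Kosterlitz–Thouless phase with infinite susceptibility. We use the following three ingredients instead.

1. Every long-time limit of the dynamics is stationary.
2. Every stationary measure is a Gibbs measure.
3. There is only one Gibbs measure.

Statement (1) is known for one-dimensional particle systems [Mo, RV], by an entropy estimate for a small time change. We reach dimension two by using reversibility. The resulting estimate is borderline, so we must improve the propagation bounds of [BDW, PW] to a linear one. Statement (2) is a continuum version of the two-dimensional free energy argument of Holley and Stroock [HS] and Fritz [Fr]. The new point is a bound on the entropy flux that is uniform in the lattice spacing.

Statement (3) is the main step. An argument in the spirit of Fröhlich and Pfister [FP] shows that Gibbs measures are invariant under translations and under $SO(N)$. This does not exclude the coexistence of several symmetric phases, which does occur for other $O(N)$-invariant interactions in two dimensions [ES]. For the lattice model with $N=2$, uniqueness among translation invariant states follows from Ginibre's inequalities [BFL], but these are not available for general $N$. Exponential decay of the two-point function of the lattice spin model with $N\geq3$ was recently proved [OAI, DHY]; we do not use it.

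Our argument perturbs the measure on a very sparse array of blocks. To first order in the density of blocks, the pressure selects the phase that maximises the expectation of the perturbation. The Lee–Yang theorem and Harnack's inequality show that a single phase is the maximiser for a whole family of perturbations. This family is essentially a partition of unity, so all phases must agree.

The Lee–Yang theorem for all $N$ was recently obtained in [LY1, LY2], extending [Du, LS]. We need a version with complex transverse fields and prove it in Appendix A.

The proof gives no rate of convergence, and we do not address the mass gap for $N\ge3$.

## 2 Preliminaries on the SPDE

### 2.1 Notation

Write $\varphi=(\varphi^1,\varphi^\perp)$ with $\varphi^\perp$ valued in $\mathbb R^{N-1}$, and $\varphi(f)=(\varphi,f)$. Let $\gamma$ be the Gaussian measure with covariance $A^{-1}$ in each component, and set
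$$
V(D)=\int_D\Big(\frac\lambda4{:}|\varphi|^4{:}+\frac\mu2{:}|\varphi|^2{:}\Big)dx .
$$

The $\sigma$-algebra of the field in $D$ is $\mathcal F_D$, the tail $\sigma$-algebra is $\mathcal T=\bigcap_R\mathcal F_{B_R^c}$, and $D^+$ is the $1$-neighbourhood of $D$. Relative entropy on $\mathcal F_D$ is denoted by $\mathbb H(\cdot|\cdot)_D$.

A *cylinder function* is a $C_b^\infty$ function of finitely many $\varphi(f)$ with $f\in C_c^\infty$. A *polynomial in $D$* is an $\mathcal F_D$-measurable element of the Wiener chaos of $\gamma$ of order at most four. A *tilt* is a function
$$
K=\exp\Big(\varphi(h)-\frac12\int b\,{:}|\varphi^\perp|^2{:}\,dx\Big),\qquad h\in C_c^\infty(\mathbb R^2,\mathbb R^N),\quad 0\le b\in C_c^\infty(\mathbb R^2). \tag{2.1}
$$
Its *size* is $\|h\|_\infty+\|b\|_{C^1}$, and we write $\pi^K=K\pi/\mathbb E_\pi[K]$. Implicit constants may depend on $N,\lambda,\mu$.

### 2.2 Solution theory

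We use the following standard facts. By the linear equation we mean $(\partial_t+A)Z=\sqrt2\dot W$.

**Proposition 2.1.**

(i) *Equation (1.1) is globally well posed on the plane and on $\mathbb T_L$. The semigroup $(P_t)$ is Feller on $E$ and commutes with $O(N)$ and with Euclidean motions.*

(ii) *Suppose that $\varphi$ solves (1.1), possibly with the extra drift $\nabla\log K$ of a tilt, on $[s,t]\times B_4(x)$, where $t\le s+2$. Let $Z$ solve the linear equation there with the same noise. If $t\ge s+1$, or if $\varphi_s=Z_s$, then*
$$
\|\varphi_t-Z_t\|_{C^{4/5}(B_2(x))}\lesssim(1+\mathcal Z)^C,\qquad \mathcal Z=\max_{n\le3}\sup_{s<r\le t}(r-s)^{n\alpha}\|{:}Z_r^{\otimes n}{:}\|_{C^{-n\alpha}(B_4(x))}.
$$
*The constant depends on $K$ only through its size. If the local $C^{-\alpha}$ norms of $Z_s$ have all moments bounded uniformly in space, then so does $\mathcal Z$.*

(iii) *The measure $\nu_L^K$ is reversible for the torus dynamics with extra drift $\nabla\log K$. The logarithm of the partition function of $\nu_L$ is $O(L^2)$.*

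(iv) *Fix $L$. As the mesh $\epsilon$ tends to $0$, the nearest neighbour lattice approximations of $\nu_L$ converge, together with the expectations of (2.1) for real or complex $h$. The stationary lattice dynamics converge in law, jointly with the solution of the linear equation and with the Wick powers of order at most four. The $H^{-1/4}$ norms of these Wick powers have moments bounded uniformly in $\epsilon$.*

For $N=1$, (i)–(iii) are in [BDW, Sections 2–3 and Appendices B–C], where (ii) is proved by the method of [MW]. These proofs apply to systems. The Gaussian, product and Schauder estimates and the linear uniqueness argument act componentwise, and the drift of a tilt only changes the lower order coefficients.

The one scalar step is a maximum principle for $(\partial_t-\Delta)v+\lambda v^3=f$. For the system $(\partial_t-\Delta)v+\lambda|v|^2v=f$ it is applied to $|v|$, which satisfies $(\partial_t-\Delta)|v|+\lambda|v|^3\le|f|$ by Kato's inequality. See also [SSZZ] for the system on the torus. Item (iv) is the usual lattice approximation of the measure [Si, Chapter VIII] and of the local solution theory [HM], neither of which depends on the number of components.

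By (ii), the laws of $\varphi_t$, for all $t\ge2$ and all initial conditions, form a tight family in $E$.

### 2.3 Regular measures

**Definition 2.2.** Given constants $(c_p)_{p\geq1}$, consider the laws of $Z_1+w_1$, where $Z$ is a stationary solution of the linear equation on some filtered probability space, $w$ is adapted, $w_0=0$, and
$$
\sup_{t\le1,\,x}\ \mathbb E\Big[\big(\|w_t\|_{H^{3/4}(B_1(x))}+\|(\partial_t+A)w_t\|_{H^{-1/4}(B_1(x))}\big)^p\Big]\le c_p .
$$
A probability measure on $\mathcal S'(\mathbb R^2,\mathbb R^N)$ is *regular* if it is a weak limit of such laws with common constants.

The regular measures with given constants form a convex, compact, translation invariant set. By Proposition 2.1(ii), the law of $\varphi_t$ is regular for $t\ge2$, with constants independent of $t$ and $\varphi_0$: take for $w$ the process $\varphi-Z$ on $[t-1,t]$, multiplied by a time cutoff. In particular, invariant measures are regular. With an additional spatial cutoff, the law of a torus solution at a time $t\geq2$ agrees on $[-L+6,L-6]^2$ with a regular measure.

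**Lemma 2.3.** *Let $\pi$ be regular and $D$ bounded. For all $p<\infty$, all events $\Omega\in\mathcal F_D$ and all polynomials $O$ in $D$,*
$$
\mathbb H(\pi|\gamma)_D\lesssim|D^+|,\qquad \pi(\Omega)\lesssim_p\Big(\frac{|D^+|}{\log(1/\gamma(\Omega))}\Big)^p,\qquad \|O\|_{L^p(\pi)}\lesssim_p|D^+|^2\|O\|_{L^2(\gamma)} . \tag{2.2}
$$
*If $\pi_n\to\pi$ with common constants, then the joint law of $\varphi$ and finitely many polynomials converges, as do the moments of these polynomials.*

*Proof.* We use the time-shifted Girsanov argument of [MRS], as in [BDW, Section 5]. Let $\chi$ be a cutoff equal to $1$ on $D$ and supported in $D^+$, and let $f=(\partial_t+A)(\chi w)$. Then
$$
\chi w_1=\int_0^1e^{-(1-t)A}\beta_t\,dt,\qquad \beta_t=2\cdot\mathbf 1_{t\ge1/2}\,e^{-(1-t)A}f_{2t-1}.
$$
The drift $\beta$ is adapted. Its energy satisfies
$$
I=\int_0^1\|\beta_t\|_{L^2}^2dt\lesssim\int_0^1(1-t)^{-1/4}\|f_t\|^2_{H^{-1/4}}dt,\qquad\text{so}\qquad \|I\|_{L^p}\lesssim_p|D^+|.
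$$

Girsanov's theorem bounds the entropy by $\mathbb E[I]/4$. Stopping the drift when its energy reaches $\tau$ and using Cauchy–Schwarz gives
$$
\pi(\Omega)\le\mathbb P(I>\tau)+e^{\tau/4}\gamma(\Omega)^{1/2}.
$$
Take $\tau=\log(1/\gamma(\Omega))$ to get the second bound. Both bounds pass to weak limits, by lower semicontinuity and by outer regularity respectively.

The third bound follows from the second and the hypercontractive estimate $\gamma(|O|>x\|O\|_{L^2(\gamma)})\le e^{-c\sqrt x}$, valid for large $x$. For the last claim, approximate $O$ in $L^2(\gamma)$ by ordinary polynomials in finitely many $\varphi(f)$. ∎

**Lemma 2.4 (Gluing).** *Let $\pi,\pi'$ be regular and let $\theta$ be smooth with $\|\theta\|_{C^3}\lesssim1$. There is a regular measure, with constants depending only on those of $\pi$ and $\pi'$, that agrees with $\pi$ in the interior of $\{\theta=1\}$ and with $\pi'$ in the interior of $\{\theta=0\}$.*

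*Proof.* Realise two representations with the same $Z$, taking $w$ and $w'$ conditionally independent given $Z$. As in the Yamada–Watanabe construction, $W$ remains a Wiener process in the joint filtration. Use $\theta w+(1-\theta)w'$ and pass to a weak limit. ∎

### 2.4 Gibbs measures

**Definition 2.5.** A regular measure $\pi$ is a *Gibbs measure* if, for all cylinder functions $F$ and all $g\in C_c^\infty(\mathbb R^2,\mathbb R^N)$,
$$
\mathcal I_\pi(F,g):=\mathbb E_\pi\Big[F\,\big((\varphi,Ag)+(V'(\varphi),g)\big)-\partial_gF\Big]=0 . \tag{2.3}
$$

The next lemma gives the DLR equations; compare [AKR].

**Lemma 2.6.** *Let $\pi$ be a regular Gibbs measure, $B$ an open disc or square, and $D\supset B^+$ a square. On $\mathcal F_D$,*
$$
d\pi=q\,e^{-V(B)}\,d\gamma\quad\text{with $q$ measurable with respect to }\mathcal F_{D\setminus B}. \tag{2.4}
$$
*Hence the conditional law given $\mathcal F_{B^c}$ is the same for all regular Gibbs measures, and it depends only on the field on $\partial B$.*

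*Proof.* By (2.2), $\pi$ has a density $r$ with respect to $\gamma$ on $\mathcal F_D$. Let $g\in C_c^\infty(B)$ with $(g,Ag)=1$. Write $\varphi=sg+\varphi'$ with $s=(\varphi,Ag)$, so that $s$ and $\varphi'$ are independent under $\gamma$.

For almost every $\varphi'$, the function $V(B)$ is a polynomial in $s$, and (2.3) says that $\partial_sr=-r\,\partial_sV(B)$ in the sense of distributions. Thus $q=re^{V(B)}$ does not depend on $s$. Let $g$ run through an orthonormal basis of $H_0^1(B)$. By Kolmogorov's zero–one law, $q$ does not depend on the Dirichlet part of $\varphi$ in $B$. The Markov property of $\gamma$ gives both claims. ∎

From now on $\nu$ denotes a fixed limit point of $(\nu_L)$. It is translation invariant.

**Lemma 2.7.** *For every tilt $K$, the measure $\nu^K$ is well defined and regular, with constants depending only on the size of $K$. It satisfies (2.3) whenever $g$ is supported away from $h$ and $b$. In particular, $\nu$ is a regular Gibbs measure. If $K'$ is another tilt, then $|\log\mathbb E_{\nu^K}[K']|$ is bounded in terms of $K'$ and the size of $K$.*

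*Proof.* By Proposition 2.1(ii)–(iii), the measures $\nu_L^K$ agree with regular measures away from the boundary of the fundamental domain. Jensen's inequality gives
$$
\mathbb E_{\nu_L^K}[\log K']\le\log\mathbb E_{\nu_L^K}[K']\le\mathbb E_{\nu_L^{KK'}}[\log K'],
$$
and (2.2) bounds both sides. The square of a tilt is a tilt, so tilts are uniformly integrable. By Lemma 2.3, $\nu_L^K\to\nu^K$ along the chosen subsequence. Identity (2.3) is Gaussian integration by parts on the torus, and it passes to the limit. ∎

## 3 Main argument

An *eternal law* is a family $(\pi_s)_{s\in\mathbb R}$ of probability measures on $E$ such that $\pi_sP_t=\pi_{s+t}$ for all $s\in\mathbb R$ and $t\ge0$.

**Theorem 3.1.** *Every eternal law is constant in $s$.*

**Theorem 3.2.** *Every invariant measure is a regular Gibbs measure.*

Let $\mathcal G$ be the set of probability measures $Y\pi_0$, where $\pi_0$ is a regular Gibbs measure and $Y$ is bounded and $\mathcal T$-measurable. Elements of $\mathcal G$ satisfy (2.4) and the last two bounds in (2.2).

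**Theorem 3.3.** *If $N\ge2$, then $\mathcal G=\{\nu\}$.*

Theorem 3.1 is proved in Section 4, Theorem 3.2 in Section 5, and Theorem 3.3 in Sections 6–7.

*Proof of Theorems 1.1 and 1.2.* Let $t_n\to\infty$ and let $\varphi^n$ be solutions with arbitrary initial conditions. By tightness we may assume that, for each $k\in\mathbb N_0$, the law of $\varphi^n_{t_n-k}$ converges in $E$ to some $\pi_{-k}$. The Feller property gives $\pi_{-k-1}P_1=\pi_{-k}$, so these measures extend to an eternal law.

By Theorems 3.1–3.3, $\pi_0$ is invariant and equal to $\nu$. This proves Theorem 1.1.

Every limit point of $(\nu_L)$ lies in $\mathcal G$, so $\nu_L\to\nu$. The symmetries of $\nu$ follow from uniqueness and Proposition 2.1(i). Reflection positivity is inherited from the lattice approximations. Finally, conditioning $\nu$ on a tail event of positive probability gives an element of $\mathcal G$, so $\mathcal T$ is trivial. ∎

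## 4 Propagation speed and eternal laws

### 4.1 Linear propagation speed

Let $\varphi$ solve (1.1), with $\varphi_0$ distributed as some solution at time $2$. Let $\varphi^L$ be the torus solution driven by the same noise on $[-L,L)^2$. Its initial condition is the periodisation of $\varphi_0$ multiplied by a smooth cutoff, supported in $B_L$ and equal to $1$ on $B_{9L/10}$.

**Proposition 4.1.** *There is a constant $C_0$ such that, for $L=C_0T$ and every $f\in C_c^\infty$,*
$$
\sup_{t\le T}|(\varphi_t-\varphi^L_t,f)|\to0\quad\text{in probability as }T\to\infty\text{ in }\mathbb N,
$$
*uniformly in the law of $\varphi_0$.*

*Proof.* On $B_{L/2}$, the difference $D=\varphi-\varphi^L$ solves
$$
\partial_tD=\Delta D-UD,\qquad D_0=0,\qquad U=1+\int_0^1V''(\varphi^L+sD)\,ds .
$$
For $k\geq1$, apply Proposition 2.1(ii) with $Z$ started from zero at time $k-1$. For $k=0$, apply it with $Z$ started from the initial conditions. This gives, for $t\in(k,k+1]$ and $x\in\mathbb Z^2\cap B_{L/2}$,
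$$
1+\|U_t\|_{C^{-2\alpha}(B_2(x))}+\|D_t\|_{L^\infty(B_2(x))}\le(t-k)^{-1/4}\mathcal N_k(x).
$$
The $\mathcal N_k(x)$ have uniformly bounded moments of all orders. The field $\mathcal N_k$ depends only on the noise in $[k-1,k+1]$, and also on $\varphi_0$ if $k=0$. So the fields $\mathcal N_k$ with $k$ of a given parity are independent.

*Step 1: a random weight.* Set $n_k=C_1\mathcal N_k(x)^2$ on the unit square centred at $x$, and $n_k=0$ elsewhere, where $C_1$ is a large constant. Define
$$
\psi_0(x)=\tfrac12|x|,\qquad \psi_{k+1}(x)=\sup_y\big(\psi_k(y)+n_k(y)-|x-y|\big),
$$
and $\psi_t=\psi_k+\sqrt{t-k}\,(\psi_{k+1}-\psi_k)$ on $[k,k+1]$. Each $\psi_t$ is $1$-Lipschitz, and $\partial_t\psi_t\ge\frac12(t-k)^{-1/2}n_k$.

Let $\chi$ be a cutoff equal to $1$ on $B_{L/4}$ and supported in $B_{L/3}$, and set $Y=\chi e^{-\psi/2}D$. Then
$$
\frac d{dt}\|Y\|_2^2\le-2\|\nabla Y\|_2^2+\int(1-\partial_t\psi)|Y|^2-2(U,Y\otimes Y)+4\int|\nabla\chi|^2e^{-\psi}|D|^2 .
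$$
Split the third term with a partition of unity at scale one. By Besov duality and interpolation, each piece is bounded, in local norms, by
$$
C\|U\|_{C^{-2\alpha}}\|Y\|_{2}^{7/4}\|Y\|_{H^1}^{1/4}\le\delta\|\nabla Y\|^2_2+C_\delta(1+\|U\|_{C^{-2\alpha}})^2\|Y\|_2^2 .
$$
For small $\delta$ and large $C_1$, the first three terms therefore have a nonpositive sum. Since $\psi\ge L/8$ on the support of $\nabla\chi$, we get for $t\leq T$ and $r\leq L/4$
$$
\|D_t\|_{L^2(B_r)}^2\lesssim e^{r+\psi_T(0)-L/8}\int_0^T\|D_s\|^2_{L^2(B_{L/3})}\,ds .
$$
The integral has expectation $O(TL^2)$. It remains to show that $\psi_T(0)\le CT$ with high probability, with $C$ independent of $L$.

*Step 2: growth of the weight.* This is a greedy lattice animal estimate [CGGK]. By definition,
$$
\psi_T(0)\le\sup_{y_0,\dots,y_{T-1},\ y_T=0}\ \sum_{k<T}\Big(n_k(y_k)-\tfrac12|y_{k+1}-y_k|\Big).
$$
For a path $(y_k)$, let $S=\lceil T+\sum_k|y_{k+1}-y_k|\rceil$. Fix $S$, a parity and an integer $j$, and let $m=\lceil4^{-j}S\rceil$.

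There are at most $(CS/m)^{3m}$ ways to choose $m$ times of this parity together with unit squares that such a path could visit at those times. Let $p_j=\sup_{k,y}\mathbb P(n_k(y)>2^j)$, which decays faster than any power of $2^{-j}$. By independence, the probability that some such path has $n_k(y_k)>2^j$ at $m$ times of this parity is at most
$$
(C4^{3j}p_j)^m\le2^{-10jm}\qquad\text{for }j\ge j_0 .
$$
The sum over $j\ge j_0$ is $O(S^{-2})$, and the sum over $S\ge T$ is $O(1/T)$.

Outside this exceptional event, and with $j_0\geq4$, every path satisfies
$$
\sum_kn_k(y_k)\le2^{j_0}T+2\sum_{j\ge j_0}2^{j+1}4^{-j}S\le2^{j_0}T+\tfrac12S .
$$
Hence $\psi_T(0)\le(2^{j_0}+1)T$. ∎

### 4.2 Proof of Theorem 3.1

We use two general facts.

- A symmetric Markov semigroup extends to an analytic contraction semigroup on $L^p$ in the sector $|\arg z|<\arccos|1-2/p|$ [LP].
- For a Markov transition function on a standard Borel space, every eternal law is a mixture of extreme ones, and distinct extreme eternal laws define mutually singular Markov processes [Dy].

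Let $(P^L_t)$ be the torus semigroup, $F$ a cylinder function with $|F|\le1$, and $a\in[0,1]$. The first fact and Cauchy's estimate give
$$
\|(P^L_{t+a}-P^L_t)F\|_{L^p(\nu_L)}\le Ca\sqrt p\,/\,t,\qquad p\ge2 .
$$
So this function is sub-Gaussian under $\nu_L$. By the entropy inequality, every probability measure $m$ satisfies
$$
\big|\mathbb E_m[(P^L_{t+a}-P^L_t)F]\big|\le\frac{Ca}t\sqrt{1+\mathbb H(m|\nu_L)} . \tag{4.1}
$$

If $m$ is the law of a torus solution at time $2$, then $\mathbb H(m|\nu_L)\lesssim L^2$. Indeed, the proof of Lemma 2.3 on the torus bounds the entropy relative to the free field by $CL^2$. Also $\mathbb E_m[V(\mathbb T_L)]\lesssim L^2$ by (2.2) on unit squares, and Proposition 2.1(iii) bounds the normalisation.

Now let $(\pi_s)$ be an eternal law. Start the dynamics from $\pi_{s-T+1}$ and compare it with the torus dynamics for $L=C_0T$. Proposition 4.1 and (4.1) give
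$$
|\mathbb E_{\pi_{s+a}}[F]-\mathbb E_{\pi_s}[F]|\le o(1)+\frac{CaL}{T-3}\qquad(T\to\infty).
$$
Hence $\|\pi_{s+a}-\pi_s\|_{\rm TV}\le Ca$ for all $s$, with the same constant for all eternal laws.

Suppose that $(\pi_s)$ is extreme. Then so is its shift $(\pi_{s+a})$. The two Markov processes have the same transition function, so their total variation distance is
$$
\lim_{s\to-\infty}\|\pi_{s+a}-\pi_s\|_{\rm TV}\le Ca .
$$
For small $a$ they are therefore not mutually singular, and so they coincide. Thus extreme eternal laws are constant, and so are their mixtures. ∎

## 5 Local entropy production

### 5.1 An inequality that is uniform in the mesh

Consider the lattice dynamics with mesh $\epsilon$ on $\mathbb T_L$. Start it from a smooth density with respect to equilibrium that is bounded above and below and has bounded derivatives. In this subsection, $\gamma$, $A$ and $V$ denote the lattice objects, and gradients refer to the inner product $(f,g)=\epsilon^2\sum_xf(x)\cdot g(x)$.

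The Lebesgue density $m_t$ of the process solves
$$
\partial_tm=\operatorname{div}(mu),\qquad u=\nabla\log m+A\varphi+V'(\varphi).
$$
For $r\in\epsilon\mathbb N_0$, let $\Lambda_r=\{|x|_1\le r\}$ and $\bar u_r=\mathbb E_m[u\,|\,\mathcal F_{\Lambda_r}]$. Define
$$
\begin{aligned}
\Phi_r&=\mathbb H(m|\gamma)_{\Lambda_r}+\mathbb E_m[V(\Lambda_r)],&\qquad h_r&=\mathbb H(m|\gamma)_{\Lambda_{r+\epsilon}}-\mathbb H(m|\gamma)_{\Lambda_r},\\
J_r&=\epsilon^2\sum_{|x|_1\le r}\mathbb E_m|\bar u_r(x)|^2,& j_r&=\epsilon^2\sum_{|x|_1=r}\mathbb E_m|\bar u_r(x)|^2 .
\end{aligned}
$$
By Jensen's inequality, $J_r$ is increasing in $r$ and $J_r\ge\sum_{s\le r}j_s$.

**Lemma 5.1.** *For $r\leq L-1$ we have $\ \partial_t\Phi_r\le-J_r+C\epsilon^{-1}\sqrt{j_rh_r}$, with $C$ a numerical constant.*

*Proof.* Let $m_r$ and $\gamma_r$ be the marginal densities on $\Lambda_r$, and set $\Psi=\log(m_r/\gamma_r)+V(\Lambda_r)$. Then $\partial_t\Phi_r=-\mathbb E_m(u,\nabla\Psi)$. For $x\in\Lambda_r$,
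$$
\nabla_x\log m_r=\mathbb E_m[\nabla_x\log m\,|\,\mathcal F_{\Lambda_r}],\qquad \nabla_x\log\gamma_r=-\mathbb E_\gamma[A\varphi(x)\,|\,\mathcal F_{\Lambda_r}].
$$
Therefore
$$
\nabla_x\Psi=\bar u_r(x)+\epsilon^{-2}\sum_{y\sim x,\ y\notin\Lambda_r}d_y,\qquad d_y=\mathbb E_m[\varphi(y)\,|\,\mathcal F_{\Lambda_r}]-\mathbb E_\gamma[\varphi(y)\,|\,\mathcal F_{\Lambda_r}] .
$$

Every site of the layer $\{|y|_1=r+\epsilon\}$ has a neighbour in $\Lambda_r$. So, for fields $w$ that vanish on $\Lambda_r$,
$$
(w,Aw)\ge\sum_{|y|_1=r+\epsilon}|w(y)|^2 .
$$
Under $\gamma(\cdot\,|\,\mathcal F_{\Lambda_r})$, the field on this layer is thus Gaussian with covariance at most the identity. The entropy inequality and the chain rule give $\sum_y\mathbb E_m|d_y|^2\le2h_r$. The claim follows by Cauchy–Schwarz. ∎

Fix integers $r_0\ge2$ and $R\ge r_0^2$, with $L$ much larger than $R$. Let $\zeta(r)$ equal $1$ for $r\le r_0$, vanish for $r\ge R$, and be affine in $\log r$ in between. The numbers $\omega_r=\zeta(r)^2-\zeta(r+\epsilon)^2$ form a probability distribution on $[r_0,R]$, and
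$$
\omega_r\lesssim\frac{\epsilon\,\zeta(r)}{r\log R},\qquad \sum_r\omega_rJ_r\ge\max\Big\{J_{r_0},\ \sum_r\zeta(r)^2j_r\Big\}.
$$
Averaging Lemma 5.1 and using Young's inequality gives
$$
\partial_t\sum_r\omega_r\Phi_r+\frac12J_{r_0}\ \lesssim\ \frac1{(\log R)^2}\sum_{r_0\le r\le R}\frac{h_r}{r^2}. \tag{5.1}
$$
Finally, suppose that $F$ and $g$ are supported in $\Lambda_{r_0}$. The lattice version of (2.3) is $\mathcal I_m(F,g)=\mathbb E_m[F\,(u,g)]$, so
$$
|\mathcal I_m(F,g)|^2\le\|F\|_\infty^2\|g\|_2^2\,J_{r_0}. \tag{5.2}
$$

### 5.2 Proof of Theorem 3.2

Let $\pi$ be invariant, and hence regular. Fix $F$ and $g$, choose $r_0$ accordingly, and fix $R$ and $T\geq3$. We approximate the stationary dynamics on the time interval $[2,T]$ in three steps.

First, by Proposition 4.1, the torus solution started from the periodisation of a sample of $\pi$ has, at each fixed time, a law that converges locally to $\pi$ as $L\to\infty$.

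Second, its law at time $2$ is absolutely continuous with respect to $\nu_L$. We approximate this law in total variation by $f\nu_L$, where $f$ is a cylinder function bounded away from zero, and restart the clock from $f\nu_L$.

Third, we start the lattice dynamics from equilibrium reweighted by $f$. This process has a bounded density with respect to the stationary lattice process. By Proposition 2.1(iv), its Wick powers converge with all moments as $\epsilon\to0$. By Duhamel's formula, so does the Girsanov energy $I$ from the proof of Lemma 2.3.

The continuum laws at times $t\ge2$ are regular near the origin, uniformly in $f$ and $L$. Take the three limits in reverse order. For $t\in[2,T]$ we obtain
$$
\limsup\mathbb H(m_t|\gamma)_{\Lambda_r}\lesssim r^2\ \ (r\geq1),\qquad \limsup\Big|\sum_r\omega_r\Phi_r(t)\Big|\le C_R,\qquad \mathcal I_{m_t}(F,g)\to\mathcal I_\pi(F,g),
$$
where $C_R$ does not depend on $T$. All quantities are bounded uniformly in $t$ at each stage, so these statements may be integrated in time.

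A dyadic decomposition and the first bound show that the sum on the right of (5.1) is $O(\log R)$ in the limit. Integrating (5.1) over $[2,T]$ and using (5.2),
$$
|\mathcal I_\pi(F,g)|^2\lesssim_{F,g}\frac{C_R}T+\frac1{\log R}.
$$
Let $T\to\infty$ and then $R\to\infty$. ∎

## 6 Symmetries and relative entropy of Gibbs measures

### 6.1 Mermin–Wagner theorem

Position-dependent rotations and translations do not preserve the measure class of $\gamma$. We correct them so that they preserve $\gamma$ exactly, at the price of a small change in $V$.

**Proposition 6.1.** *Every $\pi\in\mathcal G$ is invariant under translations and under $SO(N)$.*

*Proof.* Let $X_\infty$ be either a derivative $e\cdot\nabla$ or a constant antisymmetric $N\times N$ matrix. For large $R$, let $X=\eta\cdot\nabla$ with $\operatorname{div}\eta=0$ in the first case, and $X=\eta X_\infty$ in the second. Choose $\eta$ supported in $B_{2R}$, with $|\nabla^k\eta|\lesssim_kR^{-k}$, such that $X=X_\infty$ on $B_R$.

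The operator $X$ is antisymmetric on $L^2$. The commutator $M=[X,A]$ is a differential operator of order at most two, with coefficients supported in $B_{2R}\setminus B_R$. As maps from $H^1$ to $H^{-1}$,
$$
\|M\|\lesssim R^{-1},\qquad\|[M,X]\|\lesssim R^{-2}. \tag{6.1}
$$

*Step 1: a flow preserving $\gamma$.* Give $H^1$ the inner product $(f,Af')$. Let $B=B_{4R}$, let $\Pi$ be the orthogonal projection onto $H_0^1(B)$, and let $G=A^{-1}$. Let $G_B$ be the inverse of $A$ with Dirichlet conditions on $B$.

Since $(f,Mf)=-2(Xf,Af)$, the operator $X+\frac12G_BM$ is antisymmetric on $H_0^1(B)$. It is a bounded perturbation of $X$, so it generates an orthogonal group. Extend this group by the identity on the orthogonal complement and call it $U_s$. It induces a $\gamma$-preserving flow that fixes $\mathcal F_{B^c}$. Its generator is $X+S$, where
$$
S=\tfrac12G_BM\Pi-X(1-\Pi)=\tfrac12GM+\mathcal E .
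$$
Solutions of $Af=0$ in $B$ are smooth and exponentially small on $B_{3R}$ relative to their boundary values. Hence $\mathcal E$ and its iterated commutators with $X$ have norm $O(e^{-cR})$ on $H^1$. Moreover,
$$
[GM,X]=G[M,X]+GMGM, \tag{6.2}
$$
and the higher commutators are bounded in the same way. So $T_s=e^{-sX}U_s$ is a smooth family of bounded operators on $H^1$, with
$$
T_0'=S,\qquad T_0''=S^2+[S,X].
$$

*Step 2: Ward identities.* The chaos kernels of $V(B)$ are multiples of $\int_B\delta_x^{\otimes2}dx$ and $\int_B\delta_x^{\otimes4}dx$, with colour indices contracted in pairs. They belong to tensor powers of $H^{-1}$ and are invariant under $e^{sX}$. Hence $V(B)\circ U_s$ is obtained by applying $T_s^*$ to each factor of these kernels. It is therefore smooth in $s$ in every $L^p(\gamma)$.

Write $\mathfrak D$ for the derivative along the flow at $s=0$, and let $\xi_R=\mathfrak DV(B)$. Differentiate the invariance of $\gamma$ and use (2.4). For cylinder functions $F$, this gives
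$$
\mathbb E_\pi[\mathfrak DF-F\xi_R\,|\,\mathcal F_{B^c}]=0,\qquad\mathbb E_\pi[\xi_R^2]=\mathbb E_\pi[\mathfrak D^2V(B)] . \tag{6.3}
$$

*Step 3: $\xi_R$ is bounded in $L^2(\pi)$.* Terms of $\mathfrak D^2V(B)$ that contain $\mathcal E$ are polynomials in $B^+$ with exponentially small $L^2(\gamma)$ norm. They are negligible by (2.2).

Split the remaining terms over the $O(R^2)$ unit squares meeting $B$. Write $G=\sum_{k\geq1}G_k$, where $G_k$ has range at most $k$ and norm $O(e^{-ck})$ from $H^{-1}$ to $H^1$. By (6.2), every term contains either two factors $M$ or one factor $[M,X]$.

By (6.1), the contribution of a unit square is then a sum over $k$ of polynomials in a disc of radius $O(k)$, with $L^2(\gamma)$ norm $O(R^{-2}e^{-ck})$. By (2.2) it has $L^1(\pi)$ norm $O(R^{-2})$. Thus $\mathbb E_\pi[\xi_R^2]\lesssim1$.

*Step 4: conclusion.* The operator $S$ followed by restriction to $B_{R/2}$ has exponentially small norm. Together with (2.2), this has two consequences as $R\to\infty$. First, $\mathfrak DF$ converges in $L^2(\pi)$ to the derivative $\mathfrak D_\infty F$ of $F$ along $e^{sX_\infty}$. Second, $\xi_R$ is measurable outside $B_{R/3}$, up to an error that vanishes in $L^2(\pi)$.

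So a weak limit point $\xi$ of $(\xi_R)$ is $\mathcal T$-measurable. By (6.3),
$$
\mathbb E_\pi[Y\,\mathfrak D_\infty F]=\mathbb E_\pi[YF\xi]
$$
for all bounded $\mathcal T$-measurable $Y$. Taking $F=1$ shows that $\xi=0$. Thus $\mathbb E_\pi[\mathfrak D_\infty F]=0$ for all cylinder functions $F$, and $\pi$ is invariant under $e^{sX_\infty}$. ∎

### 6.2 Surface order relative entropy

**Lemma 6.2.** *For $\pi\in\mathcal G$ and $n\ge1$ we have $\ \mathbb H(\pi|\nu)_{[-n,n]^2}\lesssim_\pi n$.*

*Proof.* Multiplying a measure by a bounded density increases $1+\mathbb H$ by at most a constant factor. So we may assume that $\pi$ is regular.

Let $Q_k=(-n-k,n+k)^2$ and $\Sigma=Q_4\setminus Q_0$. By Lemma 2.4 there is a regular measure $\pi_1$ that equals $\pi$ in $Q_1$ and $\nu$ outside $Q_2$. Let $\pi_2$ be the same with the roles of $\pi$ and $\nu$ exchanged. Resample both measures in $Q_0$ with the DLR kernel. This changes neither their restrictions to $Q_1$ nor their restrictions to $\Sigma$.

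Set $\Phi(m)=\mathbb H(m|\gamma)_{Q_4}+\mathbb E_m[V(Q_3)]$. By (2.4) with $B=Q_3$,
$$
\mathbb H(\pi_1|\nu)_{Q_4}+\mathbb H(\pi_2|\pi)_{Q_4}=\Phi(\pi_1)-\Phi(\nu)+\Phi(\pi_2)-\Phi(\pi).
$$
For each of these four measures, the chain rule and the DLR property in $Q_0$ give
$$
\Phi(m)=\mathbb H(m|\gamma)_\Sigma+\mathbb E_m[V(Q_3\setminus Q_0)]-\mathbb E_m\log\mathbb E_\gamma[e^{-V(Q_0)}\,|\,\mathcal F_{Q_0^c}].
$$
The last term depends only on the restriction of $m$ to $Q_1$, so it cancels in the alternating sum. The other two terms are $O(n)$ by (2.2), applied to $\Sigma$ and to unit squares respectively. Finally, $\mathbb H(\pi|\nu)_{Q_1}\le\mathbb H(\pi_1|\nu)_{Q_4}$. ∎

## 7 Uniqueness of the Gibbs measure

### 7.1 Lee–Yang property

Call a complex test function $h=(h^1,h^\perp)$ *admissible* if $\operatorname{Re}h^1\ge|\operatorname{Im}h^\perp|$ pointwise. Call $k=(f,if')$ a *positive direction* if $f,f'$ are real and $f\ge|f'|$. Positive directions span all test functions over $\mathbb C$.

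**Proposition 7.1.** *Fix $0\le b\in C_c^\infty$ and let*
$$
Z(h)=\mathbb E_\nu\Big[\exp\Big(\varphi(h)-\frac12\int b\,{:}|\varphi^\perp|^2{:}\Big)\Big].
$$

(i) *Let $z\mapsto h(z)$ be an affine family that is admissible for $z$ in a connected open subset of $\mathbb C$. On that set, $Z(h(z))$ either has no zeros or vanishes identically.*

(ii) *If $h$ is admissible, $Z(h)\neq0$ and $k$ is a positive direction, then $\operatorname{Re}\partial_k\log Z(h)\ge0$.*

The proof is in Appendix A.

### 7.2 Sparse perturbations

Fix $0\le g\in C_c^\infty$ and $\delta\in(0,1]$. For smooth $y:\mathbb R^2\to\mathbb R^{N-1}$, define the tilt
$$
K_y=\exp\Big(\delta\varphi^1(g)+\varphi^\perp(gy)-\frac12\int g^2\,{:}|\varphi^\perp|^2{:}\Big).
$$
Apart from the term in $\delta$, this is the likelihood of observing $y$ when $g\varphi^\perp$ is corrupted by white noise, as in stochastic localisation [El].

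Let $\ell$ be large. For $j\in\mathbb Z^2$, a superscript $j$ denotes translation by $\ell j$. For a finite set $I\subset\mathbb Z^2\setminus\{0\}$, let $\nu_{I,\ell,y}$ be the measure $\nu$ tilted by $\prod_{j\in I}K_y^j$. By Lemma 2.7, these measures are regular and have bounded exponential moments, uniformly in $I$, $\ell$ and $\delta$.

The next lemma says that distant transverse fields have no effect.

**Lemma 7.2.** *For every $y$,*
$$
\lim_{\ell\to\infty}\ \sup_I\big|\log\mathbb E_{\nu_{I,\ell,y}}[K_y]-\log\mathbb E_{\nu_{I,\ell,0}}[K_y]\big|=0 .
$$

*Proof.* Take a sequence $(I,\ell)$ with $\ell\to\infty$ along which $\nu_{I,\ell,0}\to\pi_0$ and $\nu_{I,\ell,y}\to\pi_1$. By Lemmas 2.3 and 2.7, it suffices to show that $\pi_0=\pi_1$. Both limits are regular Gibbs measures, and the Laplace transforms converge to entire functions $\mathcal L_0$ and $\mathcal L_1$.

Let $h=(iu,v)$ with $u,v$ real. Scale $h$ down so that $\mathcal L_0(th)$ and $\mathcal L_1(th)$ do not vanish for $t\in[0,1]$. Let $k=(f,if')$ be a positive direction. We first claim that
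$$
\operatorname{Re}\partial_k\log\mathcal L_0(h)=0 . \tag{7.1}
$$

By Proposition 7.1(ii), this real part is nonnegative at every point of the form $(iu,v)$ where $\mathcal L_0\neq0$. By Proposition 6.1, $\mathcal L_0$ is invariant under the rotation that changes the signs of the first two components. This rotation preserves the form $(iu,v)$ and reverses the direction $(f,0)$. So (7.1) holds for $k=(f,0)$. The directions $(f,\pm if')$ are both positive and average to $(f,0)$, so (7.1) holds in general.

Now apply Proposition 7.1 with $b=\sum_{j\in I}(g^2)^j$ and
$$
h(z)=h+\sum_{j\in I}(\delta g,\ z\,gy)^j .
$$
These fields are admissible in the strip $|\operatorname{Im}z|<\delta/\sup_{\operatorname{supp}g}|y|$, which does not depend on $I$ or $\ell$. Far along the sequence, $Z(h(0))\ne0$. Hence $p(z)=\partial_k\log Z(h(z))$ is holomorphic in the strip and has nonnegative real part.

By Harnack's inequality and the gradient estimate for positive harmonic functions,
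$$
|p(1)-p(0)|\le C_{\delta,y}\operatorname{Re}p(0).
$$
The right side tends to zero by (7.1). Therefore $\partial_k\log\mathcal L_1(h)=\partial_k\log\mathcal L_0(h)$.

This holds for all positive directions, and hence for all directions. It also holds with $th$ in place of $h$, for $t\in[0,1]$. Integrating in $t$ gives $\mathcal L_1(th)=\mathcal L_0(th)$. By analyticity, $\mathcal L_1(iu,v)=\mathcal L_0(iu,v)$ for all real $u,v$, so $\pi_0=\pi_1$. ∎

**Proposition 7.3.** *There is a regular Gibbs measure $\bar\nu=\bar\nu_{g,\delta}$, with exponential moments bounded uniformly in $\delta$, such that*
$$
\mathbb E_\pi[K_y]\le\mathbb E_{\bar\nu}[K_y]\qquad\text{for all smooth }y\text{ and all }\pi\in\mathcal G . \tag{7.2}
$$

*Proof.* Order the points of $\Lambda=\{-n,\dots,n\}^2$, and set $I_i=\{j-i:j\in\Lambda,\ j<i\}$. Let $\bar\nu$ be a limit point of
$$
\bar\nu_{n,\ell}=\frac1{|\Lambda|}\sum_{i\in\Lambda}\nu_{I_i,\ell,0},
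$$
taking first $n\to\infty$ and then $\ell\to\infty$. It is a regular Gibbs measure, and it depends on neither $y$ nor $\pi$. We estimate the pressure
$$
p_{n,\ell}=\frac1{|\Lambda|}\log\mathbb E_\nu\Big[\prod_{i\in\Lambda}K_y^i\Big]
$$
from both sides.

For the upper bound, insert the factors one at a time. Translation invariance of $\nu$, Lemma 7.2 and concavity of the logarithm give
$$
p_{n,\ell}=\frac1{|\Lambda|}\sum_{i\in\Lambda}\log\mathbb E_{\nu_{I_i,\ell,y}}[K_y]\le\log\mathbb E_{\bar\nu_{n,\ell}}[K_y]+o_\ell(1). \tag{7.3}
$$

For the lower bound, fix $a>0$. Let $Q=(-\ell/2,\ell/2)^2$ and $\kappa_\ell=\mathbb E_\nu[K_y\wedge a\,|\,\mathcal F_{Q^c}]$. By Lemma 2.6, this is a function of the field on $\partial Q$, and it is also the conditional expectation under $\pi$.

Apply the DLR equation in each translate of $Q$, and then the entropy inequality. By translation invariance of $\pi$ and Lemma 6.2,
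$$
p_{n,\ell}\ge\frac1{|\Lambda|}\log\mathbb E_\nu\Big[\prod_{i\in\Lambda}\kappa_\ell^i\Big]\ge\mathbb E_\pi[\log\kappa_\ell]-\frac{Cn\ell}{|\Lambda|}. \tag{7.4}
$$

As $\ell\to\infty$, backward martingale convergence gives $\kappa_\ell\to\mathbb E_\pi[K_y\wedge a\,|\,\mathcal T]$. The logarithms are uniformly integrable, since
$$
\mathbb E_\pi[\log(K_y\wedge a)\,|\,\mathcal F_{Q^c}]\le\log\kappa_\ell\le\log a .
$$
Combining (7.3) and (7.4), we obtain for all $\pi\in\mathcal G$
$$
\mathbb E_\pi\log\mathbb E_\pi[K_y\wedge a\,|\,\mathcal T]\le\log\mathbb E_{\bar\nu}[K_y].
$$

The class $\mathcal G$ is stable under conditioning on tail events. So the event $\{\mathbb E_\pi[K_y\wedge a\,|\,\mathcal T]>\mathbb E_{\bar\nu}[K_y]\}$ has probability zero. Take expectations and let $a\to\infty$. ∎

### 7.3 Proof of Theorem 3.3

*Step 1: averaging over $y$.* Let $\xi$ be an independent $\mathbb R^{N-1}$-valued white noise on $\mathbb R^2$. Let $\varrho_\epsilon$ denote convolution with an even, nonnegative, compactly supported mollifier, and take $y=\varrho_\epsilon\xi$. For real $v\in C_c^\infty$, Gaussian integration gives
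$$
\mathbb E_\xi\big[e^{i\xi(v)}K_y\big]=c_\epsilon\,e^{-\|v\|_2^2/2}\exp\big(\delta\varphi^1(g)+i\varphi^\perp(g\varrho_\epsilon v)+U_\epsilon\big). \tag{7.5}
$$
Here $c_\epsilon>0$ is a constant and
$$
U_\epsilon=-\tfrac12\,{:}\big(g\varphi^\perp,(1-\varrho_\epsilon^2)\,g\varphi^\perp\big){:}\,.
$$

We have $0\le1-\varrho_\epsilon^2\le1$ and $1-\varrho_\epsilon^2\to0$ strongly. Hence $U_\epsilon\to0$ in $L^2(\gamma)$. Also, the eigenvalues $\lambda_j$ of $A^{-1/2}g(1-\varrho_\epsilon^2)gA^{-1/2}$ satisfy $0\leq\lambda_j\lesssim1/j$, by Weyl's law for $gA^{-1}g$. Thus, uniformly in $\epsilon$ and for $p\ge2$,
$$
\log\mathbb E_\gamma[e^{pU_\epsilon}]=\frac{N-1}2\sum_j\big(p\lambda_j-\log(1+p\lambda_j)\big)\lesssim p\log p .
$$
So $\gamma(U_\epsilon>t)\le\exp(-e^{ct})$ for large $t$. By (2.2), $e^{U_\epsilon}\to1$ in $L^p(\pi)$ for all $p<\infty$ and all $\pi\in\mathcal G$, including $\pi=\bar\nu$.

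Averaging (7.2) over $\xi$ and using Fatou's lemma shows that $\mathbb E_\pi[e^{\delta\varphi^1(g)}]<\infty$. Since $g\geq0$ is arbitrary and $\pi$ is $SO(N)$-invariant, every $\pi\in\mathcal G$ has finite exponential moments of all $\varphi(f)$.

By (7.2), the random variable $d=\mathbb E_{\bar\nu}[K_y]-\mathbb E_\pi[K_y]$ is nonnegative. Hence $|\mathbb E_\xi[e^{i\xi(v)}d]|\le\mathbb E_\xi[d]$. Insert (7.5), divide by $c_\epsilon$ and let $\epsilon\to0$:
$$
e^{-\|v\|_2^2/2}\,\Big|(\mathbb E_{\bar\nu}-\mathbb E_\pi)\big[e^{\delta\varphi^1(g)+i\varphi^\perp(gv)}\big]\Big|\le(\mathbb E_{\bar\nu}-\mathbb E_\pi)\big[e^{\delta\varphi^1(g)}\big]. \tag{7.6}
$$

*Step 2: the law of $\varphi^\perp$.* Let $\pi,\pi'\in\mathcal G$. Apply (7.6) to both and let $\delta\to0$. The right sides vanish, because the exponential moments of $\bar\nu_{g,\delta}$ are bounded uniformly in $\delta$. Therefore
$$
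\mathbb E_\pi[e^{i\varphi^\perp(gv)}]=\mathbb E_{\pi'}[e^{i\varphi^\perp(gv)}].
$$
Since $g$ and $v$ are arbitrary, $\varphi^\perp$ has the same law under all elements of $\mathcal G$.

*Step 3: the joint law.* Since $N\ge2$, $SO(N)$-invariance shows that $\varphi^1$ has the law of $\varphi^2$. By Step 2, this law is the same for all elements of $\mathcal G$. As $\bar\nu\in\mathcal G$, the right side of (7.6) is zero for every $\delta$. Taking $\delta=1$, we find that
$$
\mathbb E_\pi\big[e^{\varphi^1(g)+i\varphi^\perp(gv)}\big]
$$
does not depend on $\pi\in\mathcal G$, for all $g\ge0$ and all $v$.

Given real test functions $f$ and $f'$, choose $g_0\ge0$ equal to $1$ near their supports. Take $g=tg_0+sf$ and $v=f'/g$, with $(t,s)$ near $(1,0)$. Then the entire function
$$
(t,s)\mapsto\mathbb E_\pi\big[e^{t\varphi^1(g_0)+s\varphi^1(f)+i\varphi^\perp(f')}\big]
$$
is independent of $\pi$ on an open subset of $\mathbb R^2$, and hence on $\mathbb C^2$. Its value at $(t,s)=(0,i)$ is the characteristic functional of $\pi$ at $(f,f')$. So $\mathcal G=\{\nu\}$. ∎

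## Appendix A. Proof of the Lee–Yang property

Let $P$ be a real polynomial on $\mathbb R^n$ of degree $d$, with top-degree part $P_d$. If $P_d(e)\ne0$, say that $P$ is *real-rooted in direction $e$* when $s\mapsto P(x+se)$ has only real roots $\lambda_1(x)\le\dots\le\lambda_d(x)$ for every real $x$. We use two classical theorems, applied to the homogenisation of $P$.

- **Gårding [Ga].** If $P$ is real-rooted in direction $e$, then it is real-rooted in every direction of the component of $\{P_d\ne0\}$ that contains $e$. Each $\lambda_j$ is nonincreasing along these directions.
- **Nuij [Nu].** Such a $P$ is a limit of polynomials of degree $d$ with the following two properties: the roots of $s\mapsto P(x+se)$ are real and simple for all $x$, and those of $s\mapsto P_d(x+se)$ are real and simple for all $x\notin\mathbb Re$.

Let $\Gamma$ be an open convex cone. Call $P$ *$\Gamma$-stable* if $P_d\neq0$ on $\Gamma$ and $P$ is real-rooted in the directions of $\Gamma$. A $\Gamma$-stable polynomial has no zeros in $\mathbb R^n+i\Gamma$.

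**Lemma A.1.** *Suppose that $e+\sum_{a=1}^mn_ae_a\in\overline\Gamma$ for all $n\in\mathbb R^m$ with $|n|\le1$, where $m\ge0$. If $P$ is $\Gamma$-stable, then so is*
$$
P^{(t)}=\exp\Big(t\Big(\sum_a\partial_{e_a}^2-\partial_e^2\Big)\Big)P\qquad\text{for all }t\ge0 .
$$

*Proof.* The top-degree part does not depend on $t$, and real-rootedness passes to limits. After adding a small element of $\Gamma$ to $e$, we may assume that $e+\sum n_ae_a\in\Gamma$ for $|n|\le r$, with some $r>1$. By Gårding's theorem, it suffices to prove real-rootedness in direction $e$. We may replace $P$ by a Nuij approximation whose top-degree part does not vanish on $\{e+\sum n_ae_a:|n|\le r\}$.

For bounded $t$ and for $x$ far from the line $\mathbb Re$, the roots of $s\mapsto P^{(t)}(x+se)$ are real and simple, by comparison with the top-degree part. So if the roots do not stay real and simple, there is a first time $t_0>0$ and a point $x_0$ at which some of them coincide. At time $t_0$ all roots are still real.

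For $t<t_0$, the roots $\lambda_j(t,x)$ are smooth. Write $\nabla=(\partial_{e_a})_a$ and $\Delta=\sum_a\partial^2_{e_a}$. Since $\partial_e\lambda_j=-1$, Gårding's monotonicity gives $|\nabla\lambda_j|\le1/r$. Differentiate $P^{(t)}(x+se)=c\prod_j(s-\lambda_j)$ and compare residues at $s=\lambda_j$:
$$
\partial_t\lambda_j=\Delta\lambda_j+2\sum_{k\ne j}\frac{a_{jk}}{\lambda_j-\lambda_k},\qquad a_{jk}=1-\nabla\lambda_j\cdot\nabla\lambda_k\in[1-r^{-2},2].
$$

Let $\lambda_p=\dots=\lambda_q$, with $p<q$, be a maximal group of equal roots at $(t_0,x_0)$. Set
$$
\psi=\sum_{j=p}^q\Big(j-\frac{p+q}2\Big)\lambda_j .
$$
Then $\psi\ge0$, $\psi$ is continuous up to time $t_0$, and $\psi(t_0,x_0)=0$. As $(t,x)\to(t_0,x_0)$ with $t<t_0$,
$$
(\partial_t-\Delta)\psi=2\sum_{p\le j<k\le q}\frac{(k-j)\,a_{jk}}{\lambda_k-\lambda_j}+O(1)\to+\infty .
$$
So $\psi+|x-x_0|^2+(t_0-t)$ is a strict supersolution in a small backward cylinder. It is bounded away from zero on the parabolic boundary, yet it vanishes at $(t_0,x_0)$. This contradicts the minimum principle. ∎

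*Proof of Proposition 7.1.* Write (ii) in the form $\operatorname{Re}(\overline Z\,\partial_kZ)\ge0$. By Hurwitz's theorem, (i) and (ii) are preserved under locally uniform limits. By Lemma 2.7 and Proposition 2.1(iv), it therefore suffices to treat a finite lattice $\Lambda$.

Use $\varphi_j\cdot\varphi_{j'}=\frac12(|\varphi_j+\varphi_{j'}|^2-|\varphi_j|^2-|\varphi_{j'}|^2)$ and $-|\varphi^\perp_j|^2=(\varphi_j^1)^2-|\varphi_j|^2$. The lattice density then takes the form
$$
\exp\Big(\sum_v|\varphi(v)|^2+\sum_w\varphi^1(w)^2\Big)\prod_{j\in\Lambda}e^{-a|\varphi_j|^4-c_j|\varphi_j|^2}.
$$
Here $a>0$, $c_j\in\mathbb R$, the sums run over finitely many vectors $v,w\in[0,\infty)^\Lambda$, and $\varphi(v)=\sum_jv_j\varphi_j$.

With $\kappa=2aR^4$, the function $e^{-a|\varphi|^4}$ is the dominated limit, as $R\to\infty$, of
$$
(1-|\varphi|^2/R^2)_+^{\kappa}\,e^{\kappa|\varphi|^2/R^2}.
$$
For large $R$ we have $\kappa/R^2\ge c_j$, so the remaining on-site Gaussian factors can be included in the sum over $v$. We may thus assume that the single-site density is $(1-|\varphi_j|^2/R^2)_+^\kappa$. Its Laplace transform is a Bessel function,
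$$
\text{const}\cdot\prod_{l\ge1}\big(1+h_j\cdot h_j/s_l\big),\qquad s_l>0 .
$$

The function $Z$ is obtained from the product of these transforms by applying
$$
\exp\Big(\sum_v|\partial_h(v)|^2+\sum_w\partial_{h^1}(w)^2\Big),
$$
which is an average over real Gaussian shifts of $h$. Partial products over $l$ are bounded by $e^{R|h_j|}$. By dominated convergence, we may replace each infinite product by a finite one.

Set $x_j=(ih_j^1,h_j^\perp)$, and let $\Gamma=\{y:y_j^1>|y_j^\perp|\text{ for all }j\}$. Admissibility of $h$ means that $\operatorname{Im}x\in\overline\Gamma$. Each factor
$$
s_l+h_j\cdot h_j=s_l+|x_j^\perp|^2-(x_j^1)^2
$$
is $\Gamma$-stable. With $\mathbf e_1,\dots,\mathbf e_N$ the standard basis of $\mathbb R^N$, the differential operators become
$$
|\partial_h(v)|^2=\sum_{a\ge2}\partial_{v\otimes\mathbf e_a}^2-\partial^2_{v\otimes\mathbf e_1},\qquad\partial_{h^1}(w)^2=-\partial^2_{w\otimes\mathbf e_1}.
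$$
Both are of the type in Lemma A.1, so $Z$ is a $\Gamma$-stable polynomial in $x$.

Hence $Z$ has no zeros with $\operatorname{Im}x\in\Gamma$, and (i) follows by Hurwitz's theorem. For such $x$ and a positive direction $k$, all zeros of $z\mapsto Z(h+zk)$ lie in $\{\operatorname{Re}z<0\}$. The logarithmic derivative at $z=0$ therefore has nonnegative real part, and (ii) follows by continuity. ∎

## References

[AKR] S. Albeverio, Yu. Kondratiev, M. Röckner, Ergodicity for the stochastic dynamics of quasi-invariant measures with applications to Gibbs states, *J. Funct. Anal.* 149 (1997).

[BD] R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, *Comm. Pure Appl. Math.* 77 (2024).

[BDW] R. Bauerschmidt, B. Dagallier, H. Weber, Holley–Stroock uniqueness method for the $\varphi^4_2$ dynamics, arXiv:2504.08606.

[BFL] J. Bricmont, J.-R. Fontaine, L. Landau, On the uniqueness of the equilibrium state for plane rotators, *Comm. Math. Phys.* 56 (1977).

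[CGGK] J. T. Cox, A. Gandolfi, P. Griffin, H. Kesten, Greedy lattice animals I: upper bounds, *Ann. Appl. Probab.* 3 (1993).

[DS] M. Delgadino, S. Smith, Mass generation for the two dimensional O(N) linear sigma model in the large N limit, arXiv:2601.19630.

[DHY] J. Ding, F. Huang, P. Yang, Exponential decay for the two-dimensional Heisenberg model, arXiv:2611.04908.

[DHYZ] P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.

[Du] F. Dunlop, Zeros of the partition function and Gaussian inequalities for the plane rotator model, *J. Stat. Phys.* 21 (1979).

[Dy] E. B. Dynkin, Sufficient statistics and extreme points, *Ann. Probab.* 6 (1978).

[El] R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, *Geom. Funct. Anal.* 23 (2013).

[ES] A. van Enter, S. Shlosman, First-order transitions for $n$-vector models in two and more dimensions: rigorous proof, *Phys. Rev. Lett.* 89 (2002).

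[Fr] J. Fritz, Stationary measures of stochastic gradient systems, infinite lattice models, *Z. Wahrsch. Verw. Gebiete* 59 (1982).

[FP] J. Fröhlich, C.-E. Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, *Comm. Math. Phys.* 81 (1981).

[Ga] L. Gårding, An inequality for hyperbolic polynomials, *J. Math. Mech.* 8 (1959).

[GJS] J. Glimm, A. Jaffe, T. Spencer, Phase transitions for $\varphi^4_2$ quantum fields, *Comm. Math. Phys.* 45 (1975).

[HM] M. Hairer, K. Matetski, Discretisations of rough stochastic PDEs, *Ann. Probab.* 46 (2018).

[HS] R. Holley, D. Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, *Comm. Math. Phys.* 55 (1977).

[LS] E. Lieb, A. Sokal, A general Lee–Yang theorem for one-component and multicomponent ferromagnets, *Comm. Math. Phys.* 80 (1981).

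[LP] V. Liskevich, M. Perelmuter, Analyticity of submarkovian semigroups, *Proc. Amer. Math. Soc.* 123 (1995).

[LY1] A multicomponent Lee–Yang theorem, arXiv:2612.50609.

[LY2] Lee–Yang circle theorem for the $O(D)$ model, arXiv:2612.44175.

[MRS] J. Mattingly, M. Romito, L. Su, The Gaussian structure of the singular stochastic Burgers equation, *Forum Math. Sigma* 10 (2022).

[MW] A. Moinat, H. Weber, Space-time localisation for the dynamic $\Phi^4_3$ model, *Comm. Pure Appl. Math.* 73 (2020).

[Mo] T. Mountford, A coupling of infinite particle systems, *J. Math. Kyoto Univ.* 35 (1995).

[Nu] W. Nuij, A note on hyperbolic polynomials, *Math. Scand.* 23 (1968).

[OAI] OpenAI, Exponential decay in two-dimensional classical O(n) models, preprint (2026), github.com/openai/math.

[PW] J. Peroni, H. Weber, Ergodicity of the infinite-volume $\Phi^4_3$ dynamics up to the critical temperature, arXiv:2612.37339.

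[RV] A. Ramírez, S. R. S. Varadhan, Relative entropy and mixing properties of interacting particle systems, *J. Math. Kyoto Univ.* 36 (1996).

[SSZZ] H. Shen, S. Smith, R. Zhu, X. Zhu, Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization, arXiv:2005.09279.

[Si] B. Simon, *The $P(\phi)_2$ Euclidean (Quantum) Field Theory*, Princeton University Press, 1974.
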